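\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{cite,times}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[Time-domain scattering by random gratings]{Asymptotic completeness of
time-domain scattering by randomly perturbed periodic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of waves in a diffraction grating with random
imperfections. If the permittivity has a nondegenerate random component, of any
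strength, then almost surely every wave of finite energy leaves the grating and
becomes a free wave. No guided wave survives. This holds for bounded measurable
media in the plane, and in every dimension under unique continuation. For all
stationary media we also prove an a priori estimate which is independent of the
time, and the well-posedness of plane wave diffraction for almost every
frequency and angle. The method shows in addition that the Anderson surface
model has no surface states in the free band, in any dimension and at any
disorder.
\end{abstract}
\maketitle

\section{Introduction}

A diffraction grating reflects and transmits waves, but it also acts as an open
waveguide, and the energy in a guided mode travels along the structure forever.
No manufactured grating is exactly periodic. We ask what becomes of a wave at
large times when the grating has random imperfections, and we show that all of
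its energy is radiated.

For periodic structures the theory is well developed. The time-harmonic problem
is uniquely solvable outside a discrete set of frequencies, and guided modes
exist under mild conditions \cite{BS}; see \cite{HKZ} for recent work on the
exceptional frequencies. The spectral theory is studied in \cite{Wi, FK, FS}.
The guided modes form additional scattering channels, so the wave operators are
in general not complete. In the time domain, Gao and Li \cite{GL} proved
well-posedness for plane wave incidence on a grating with bounded measurable
coefficients. They obtained a priori estimates on $(0,T)$ whose constants grow
like $T$ and $T^{3/2}$. Their method has been extended to Maxwell's equations in
unbounded and biperiodic structures \cite{GL2, BHLW}. Estimates of this kind do
not describe the limit $T\to\infty$.

Much less is known without periodicity. Time-harmonic scattering by lossless
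rough surfaces and layers has been shown to be well posed under geometric or
monotonicity conditions which exclude guided waves \cite{CMT, CE}. For random
surfaces the existence of a statistically homogeneous solution is usually
postulated \cite{NOM}. That random imperfections make guided modes leak is known
from perturbation theory \cite{Ma} and from scaling limits with weak disorder
\cite{Go}. At a fixed strength of the disorder, the question is whether there
are surface states in the sense of Davies and Simon \cite{DS}. The closest
results are those of Jak\v si\'c and Last for the discrete Laplacian in a
half-space with a random boundary potential. They proved that the spectrum in
the free band is purely absolutely continuous \cite{JL1}, and that it contains
no surface states if the dimension is two and the disorder is small or large
\cite{JL2}. Absolute continuity alone does not decide the question, since the
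guided waves of a periodic structure have absolutely continuous spectrum. To our
knowledge, no result for arbitrary disorder was available, either on the lattice
or for the wave equation.

Our main result is Theorem \ref{main}. It applies to any periodic, or more
generally stationary, layer whose permittivity is perturbed by independent
random functions in a small ball of each cell. The perturbation may be as weak
and as smooth as we please, but it must have a complete set of random modes.
Then almost surely the wave operators are unitary, and for every solution of
finite energy the energy in the whole infinite layer tends to zero. Two further
results need only stationarity, and thus include quasi-periodic gratings and
random interfaces. Theorem \ref{apriori} bounds the mean energy of an incident
beam in the layer, integrated over all times. Theorem \ref{plane} gives
existence and uniqueness for plane wave incidence at almost every frequency and
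angle, without any monotonicity condition. Finally, Theorem \ref{lattice}
removes the restrictions on the dimension and the disorder in the lattice model.

The difficulty is that the perturbation does not decay along the layer, and we
have no control of localization or transport in it. We use two qualitative
facts instead. First, a stationary layer has finitely many states per cell below
a given frequency, and therefore cannot retain any energy which comes from
outside. This is proved by combining stationarity with Rosenblum's
Hilbert--Schmidt argument \cite{Ro}. Second, if a layer has propagating guided
waves, then a suitable local defect feeds them from outside. A random medium
with a local defect is again a typical medium, so it can have no such waves.
This use of local modifications is in the spirit of Burton and Keane \cite{BK}.
The singular spectrum is excluded by spectral averaging \cite{CH, JL1} and a
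form of the Fermi golden rule (cf. \cite{AHS}).

Section \ref{PF} describes the model and prepares the deterministic tools. The
four theorems are stated and proved in section \ref{SP}. Section \ref{CL}
discusses what remains open.

\section{Problem formulation}\label{PF}

We first state the assumptions on the medium. We then construct the wave
operators, study the effect of a local defect, and formulate the diffraction
problem for a plane wave.

\subsection{A model problem}

Let $d=n+1\geq2$ and $(x,z)\in\R^n\times\R$. Consider the wave equation
\begin{equation}\label{wave}
\varepsilon\,\partial_t^2u+Lu=0,\qquad Lu=-\nabla\cdot(\mu^{-1}\nabla u).
\end{equation}
For $d=2$ it is the model of \cite{GL} for the transverse electric polarization,
and for $d=3$ it describes acoustic waves. A \emph{medium} is a pair
$\omega=(\varepsilon,\mu)$ of measurable functions such that
\begin{equation}\label{bounds}
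0<\varepsilon_{\min}\leq\varepsilon\leq\varepsilon_{\max},\qquad
0<\mu_{\min}\leq\mu\leq\mu_{\max},
\end{equation}
and $\varepsilon=\varepsilon_j$, $\mu=\mu_j$ in $\Omega_j$, where
$\Omega_1=\{z>h\}$ and $\Omega_2=\{z<-h\}$. All these constants are fixed. Put
$c_j=(\varepsilon_j\mu_j)^{-1/2}$ and
\[
S_R=\R^n\times(-R,R),\qquad Q_R=(0,1)^n\times(-R,R),\qquad
(\tau_\ell u)(x,z)=u(x+\ell,z).
\]
The energy of $u$ in a set $D$ is
\[
e(u,t;D)=\int_D\bigl(\varepsilon|\partial_tu|^2+\mu^{-1}|\nabla u|^2\bigr)
\dd x\dd z.
\]

We give the set of media the $L^1_{\rm loc}$ topology and let $\omega$ be
random. We use the following assumptions.

\begin{enumerate}
\item[(S)] \emph{Stationarity.} The law of $\omega$ is invariant under
$\tau_\ell$ for all $\ell\in\Z^n$.

\item[(U)] \emph{Unique continuation.} Almost surely, if $a$ is bounded and
real, $Lu=au$ in a ball, and $u$ vanishes on a nonempty open subset, then $u$
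vanishes in the ball.

\item[(R)] \emph{Local randomness.} There is a ball $B\subset S_h$ such that
\[
\varepsilon=\varepsilon^\flat+q(\xi),\qquad q(\xi)=\sum_{m\geq0}\xi_mb_m .
\]
The $\xi_m\in[-1,1]$ are independent random variables with densities, and they
are independent of $(\varepsilon^\flat,\mu)$. The $b_m$ are fixed real functions
which vanish outside $B$, with $\sum\|b_m\|_\infty<\infty$ and $b_0>0$ in $B$.
They are complete: if $g\in L^1(B)$ and $\int b_mg=0$ for all $m$, then $g=0$.
The bounds \eqref{bounds} hold for all values $\xi_m\in[-1,1]$.
\end{enumerate}

Assumption (U) always holds if $d=2$ \cite{Al}. In higher dimensions it holds
if $\mu$ is Lipschitz continuous \cite[Section 17.2]{Ho}. The basic example for
(S) and (R) is a periodic grating with errors,
\[
\varepsilon(x,z)=\varepsilon_{\rm per}(x,z)+\sum_{\ell\in\Z^n}\sum_{m\geq0}
\xi_{\ell,m}b_m(x-\ell,z),\qquad\mu=\mu_{\rm per}.
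\]
Here $B\subset Q_h$, the $\xi_{\ell,m}$ are independent and uniformly
distributed, and the $b_m$ are small multiples of the monomials times a smooth
function which is positive exactly in $B$. The periodic background may be
replaced by any stationary medium independent of the $\xi_{\ell,m}$.

Let $H=\varepsilon^{-1}L$ be the nonnegative self-adjoint operator in
$\HH=L^2(\R^d;\varepsilon\dd x\dd z)$ with form domain $H^1(\R^d)$. Its
resolvent depends strongly continuously on $\omega$, so its spectral measures,
their Lebesgue decompositions, and the wave operators below are measurable in
$\omega$. Inner products are linear in the first argument, $\|\cdot\|_\HS$ is
the Hilbert--Schmidt norm, and an operator is called \emph{real} if it commutes
with complex conjugation. We write $a\lesssim b$ if $a\leq Cb$ with $C$
depending only on $d$ and the bounds \eqref{bounds}. We shall use that weak
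solutions of $Lu=au$ are continuous, by De Giorgi's theorem, and that the
equation passes to $L^2_{\rm loc}$ limits, by Caccioppoli's inequality.

\subsection{Wave operators}

Let $H_0=-c_j^2\Delta$ with the Dirichlet condition in
$\HH_0=L^2(\Omega_1\cup\Omega_2;\varepsilon\dd x\dd z)$. A \emph{free wave} is a
solution of $\partial_t^2w+H_0w=0$ with finite energy, extended by zero to
$S_h$. For $p=(j,\alpha,\beta)\in\{1,2\}\times\R^n\times(0,\infty)$ put
\[
u_p^0=\kappa_je^{\ii\alpha\cdot x}\sin(\beta(|z|-h))\one_{\Omega_j},\qquad
\lambda(p)=c_j^2(|\alpha|^2+\beta^2).
\]
This is a plane wave incident from $\Omega_j$ together with its mirror
reflection. Its frequency is $\lambda(p)^{1/2}$, and its angle $\theta$ with the
layer satisfies $\sin\theta=\beta(|\alpha|^2+\beta^2)^{-1/2}$. We choose
$\kappa_j>0$ so that $\hat f\mapsto f=\int\hat f(p)u^0_p\dd p$ is unitary from
$L^2({\rm d}p)$ onto $\HH_0$, where the integral includes the sum over $j$. Let
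$\DD$ be the dense set of those $f$ for which $\hat f$ is smooth with compact
support in $\{\beta>0\}$.

Put $h_*=h+2$. Let $J:\HH_0\to\HH$ be the multiplication by a smooth function
$0\leq\chi(z)\leq1$ which equals $0$ for $|z|\leq h+1$ and $1$ for
$|z|\geq h_*$. The operator
\[
V=HJ-JH_0=-c_j^2(2\chi'\partial_z+\chi'')
\]
does not depend on the medium, and its coefficients vanish outside $S_{h_*}$.

\begin{lemm}\label{WO}
For every medium the strong limits
$W_\pm=\lim_{s\to\pm\infty}e^{\ii sH}Je^{-\ii sH_0}$ exist. They are isometries,
they intertwine $H_0$ and $H$, and they are exchanged by complex conjugation.
For $f\in\HH_0$,
\begin{equation}\label{inv}
e^{-\ii t\sqrt H}W_\pm f-Je^{-\ii t\sqrt{H_0}}f\to0\quad\text{as }
t\to\pm\infty.
\end{equation}
If $\varphi\in H^1(\R^d)$ and
$\int_0^\infty\|e^{-\ii tH}\varphi\|^2_{L^2(S_{h_*})}\dd t<\infty$, then
$\varphi\in\Ran W_+$.
\end{lemm}

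\begin{proof}
Let $f\in\DD$ and let $s,t$ have the same sign. Plancherel's identity in $x$ and
two integrations by parts in $\beta$ give
\begin{equation}\label{nsp}
\|e^{-\ii sH_0-\ii t\sqrt{H_0}}f\|_{H^1(S_R)}\leq C_{f,R}(1+|s|+|t|)^{-2}.
\end{equation}
The derivative of $e^{\ii sH}Je^{-\ii sH_0}f$ is
$\ii e^{\ii sH}Ve^{-\ii sH_0}f$, which is therefore integrable. Hence the limits
exist, and they are isometric because $(1-\chi)e^{-\ii sH_0}f\to0$. The
intertwining and conjugation properties follow from the definition. The same
estimate gives $\|(W_\pm-J)e^{-\ii t\sqrt{H_0}}f\|\leq C_f(1+|t|)^{-1}$ for
$\pm t>0$, and \eqref{inv} follows by density.

For the last assertion, let $g\in\Ran\one_{[0,N]}(H_0)$. Plancherel's identity
in $(x,t)$, with $\lambda$ in place of $\beta$ as a variable, yields
\[
\int_\R\|Ve^{-\ii tH_0}g\|^2\dd t\leq C\int|\hat g|^2\,
\frac{\beta^2+\sup_{0<y<2}\sin^2\beta y}{\beta}\dd p\leq C_N\|g\|^2 .
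\]
Put $\varphi(t)=e^{-\ii tH}\varphi$ and $f(t)=e^{\ii tH_0}J^*\varphi(t)$. Since
$\partial_t\langle f(t),g\rangle=-\ii\langle\varphi(t),Ve^{-\ii tH_0}g\rangle$,
the Cauchy--Schwarz inequality shows that $\one_{[0,N]}(H_0)f(t)$ converges in
norm as $t\to\infty$. Moreover $\|H_0^{1/2}f(t)\|$ is bounded, so $f(t)$
converges to some $f$. Thus $W_+f=\lim e^{\ii tH}\chi^2\varphi(t)$. This limit
is $\varphi$, because $(1-\chi^2)\varphi(t)\to0$ along a sequence of times.
\end{proof}

\begin{lemm}\label{HSL}
For every bounded measurable set $Q$ and $K>0$, as operators from $\HH$ to
$L^2(Q)$,
\[
\|\one_Q\one_{[0,K^2]}(H)\|_\HS^2\lesssim|Q|K^d,\qquad
\|\one_Q(H+1)^{-d}\|_\HS^2\lesssim|Q|.
\]
\end{lemm}

\begin{proof}
Nash's inequality gives $\|e^{-sH}\|_{\HH\to L^\infty}\lesssim s^{-d/4}$
\cite[Section 2.4]{Da}. Hence $\one_{[0,K^2]}(H)$ and $(H+1)^{-d}$ map $\HH$ to
$L^\infty$ with norms $\lesssim K^{d/2}$ and $\lesssim1$. Any such operator $A$
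satisfies $\|\one_QA\|^2_\HS\leq|Q|\,\|A\|^2_{\HH\to L^\infty}$.
\end{proof}

\subsection{Local defects}\label{LD}

We represent $H$ as the multiplication by $\lambda$ in a direct integral
$\int^\oplus\hh(\lambda)\dd\nu(\lambda)$ over $(0,\infty)$, where $\nu$ is the
sum of Lebesgue measure and a finite singular measure. The section which
represents $\varphi$ is denoted by $\tilde\varphi$. The next lemma is the
classical expansion in generalized eigenfunctions.

\begin{lemm}\label{EE}
There are operators $\Phi(\lambda):\hh(\lambda)\to L^2_{\rm loc}(\R^d)$ such
that $\int_0^N\|\one_Q\Phi\|_\HS^2\dd\nu<\infty$ for all $N$ and bounded $Q$,
and
\begin{equation}\label{exp}
\varphi=\int\Phi(\lambda)\tilde\varphi(\lambda)\dd\nu(\lambda)
\end{equation}
whenever $\tilde\varphi$ has bounded support. For $\nu$-almost every $\lambda$,
the operator $\Phi(\lambda)$ is injective and its range consists of solutions of
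$Lu=\lambda\varepsilon u$.
\end{lemm}

\begin{proof}
A Hilbert--Schmidt operator on a direct integral has a square integrable kernel,
so Lemma \ref{HSL} provides $\Phi$. By \eqref{exp}, a section of the measurable
field $\ker\Phi(\lambda)$ represents the zero vector, which proves injectivity.
Fix $\varphi$ and put $u=\Phi(\lambda)\tilde\varphi(\lambda)$. For $\nu$-almost
every $\lambda$, as the interval $I$ centered at $\lambda$ shrinks,
$\nu(I)^{-1}\one_I(H)\varphi\to u$ and
$\nu(I)^{-1}H\one_I(H)\varphi\to\lambda u$ in $L^2_{\rm loc}$. Hence
$Lu=\lambda\varepsilon u$. We apply this to countably many sections which are
total in each fiber.
\end{proof}

For the rest of this subsection, fix a medium with the unique continuation
property and a ball $B\subset S_h$. Let $M:\HH\to L^2(B)$ be the restriction, so
that $M^*g=\varepsilon^{-1}g$. Then $M\Phi(\lambda)$ is injective for
$\nu$-almost every $\lambda$. In particular,
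\begin{equation}\label{cyc}
\text{a reducing subspace of $H$ whose elements vanish in $B$ is }\{0\}.
\end{equation}
For ${\rm Im}\,\zeta>0$ define the compact operator
\[
G(\zeta)=M(H-\zeta)^{-1}M^*=\one_B(L-\zeta\varepsilon)^{-1}\one_B
\quad\text{in }L^2(B).
\]
The Birman--Entina theorem \cite[Section 6.1]{Ya} states that, if $A$ is
Hilbert--Schmidt, then $A(H-\lambda-\ii\eta)^{-1}A^*$ converges in the
Hilbert--Schmidt norm as $\eta\downarrow0$ for almost every $\lambda$. We apply
it to $A=M\one_{[0,N]}(H)$ and note that the rest of $G$ is analytic across
$(0,N)$. Thus $G(\lambda)=G(\lambda+\ii0)$ exists in norm for almost every
$\lambda>0$. Here and below, ``almost every $\lambda$'' refers to Lebesgue
measure. Since the coefficients are real,
\[
G(\lambda)=G_1+\ii G_2,\qquad G_1,G_2\text{ real and self-adjoint},\qquad
G_2\geq0 .
\]

The operator $W_-$ acts by isometries
$\tilde W(\lambda):\hh_0(\lambda)\to\hh(\lambda)$ on the spectral fibers
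$\hh_0(\lambda)\neq\{0\}$ of $H_0$. Let $\hh_{\rm g}(\lambda)$ be the orthogonal
complement of $\Ran\tilde W(\lambda)$, and put
\[
\Psi=M\Phi\tilde W,\qquad\Theta=M\Phi|_{\hh_{\rm g}},\qquad
\rho=\Psi\Psi^*,\qquad\sigma=\Theta\Theta^* .
\]
The range of $\Psi(\lambda)$ consists of the fields which are generated from
outside, and that of $\Theta(\lambda)$ of the guided fields. For almost every
$\lambda$, both operators are injective and
\begin{equation}\label{split}
\Ran\Psi\cap\Ran\Theta=\{0\},\qquad G_2=\pi(\rho+\sigma)\neq0 .
\end{equation}
The second identity holds because $\pi^{-1}\langle G_2g,g\rangle$ is the density
of the spectral measure of $M^*g$.

\begin{lemm}\label{LS}
Let $(\varepsilon+q,\mu)$ be another medium, with $q=0$ outside $B$, and mark
its objects by a prime. Then
$(I-\lambda G(\lambda)q)\Psi'(\lambda)=\Psi(\lambda)$ for almost every
$\lambda$.
\end{lemm}

\begin{proof}
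Let $f\in\HH_0$ have a bounded section $\tilde f$ with bounded support, and put
$u(t)=e^{-\ii tH}W_-f$. Then
$Mu(t)=\int e^{-\ii t\lambda}\Psi\tilde f\dd\lambda$ belongs to
$L^2(\R;L^2(B))$. Hence
\[
U_T(\zeta)=\int_{-T}^\infty e^{\ii t\zeta}Mu(t)\dd t
=-\ii e^{-\ii T\zeta}M(L-\zeta\varepsilon)^{-1}\varepsilon u(-T)
\]
has boundary values almost everywhere, and they converge to $2\pi\Psi\tilde f$
in $L^2$ as $T\to\infty$. The same is true for the second medium. The resolvent
identity gives
\[
(I-\zeta G(\zeta)q)U_T'(\zeta)-U_T(\zeta)
=-\ii e^{-\ii T\zeta}M(H-\zeta)^{-1}y_T,
\]
where $y_T=(1+q/\varepsilon)u'(-T)-u(-T)$. Both $u(-T)$ and $u'(-T)$ are
asymptotic to $Je^{\ii TH_0}f$, and $qJ=0$. Therefore $\|y_T\|\to0$. For
$g\in L^2(B)$, the function $\langle M(H-\zeta)^{-1}y_T,g\rangle$ is the Cauchy
transform of a measure whose total variation tends to zero. By Kolmogorov's weak
type inequality, its boundary values tend to zero in measure. It remains to use
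countably many $g$ and $f$.
\end{proof}

\subsection{Transparent boundary condition}

Assume (S). A random field $u$ is called \emph{$\alpha$-stationary} if
\[
u(\omega,x+\ell,z)=e^{\ii\alpha\cdot\ell}u(\tau_\ell\omega,x,z),\qquad
\ell\in\Z^n.
\]
Let $Y_\alpha$ be the Hilbert space of $\alpha$-stationary fields $g(\omega,x)$
with $\|g\|^2=\E\int_{(0,1)^n}|g|^2\dd x<\infty$. The translations in $x$ form a
strongly continuous unitary group in $Y_\alpha$, with generator
$D_x=-\ii\nabla_x$. For ${\rm Im}\,\zeta\geq0$ define the Dirichlet-to-Neumann
operators
\[
\mathscr B_j(\zeta)=\ii\bigl(c_j^{-2}\zeta-|D_x|^2\bigr)^{1/2},
\]
where the root lies in the closed first quadrant. Let $\Gamma_j$ be the plane
$|z|=h_*$ in $\Omega_j$.

Given $p$, with $\lambda=\lambda(p)$, the diffraction problem is to find an
$\alpha$-stationary field $u$ such that $\E\|u\|^2_{H^1(Q_R)}<\infty$ for all
$R$ and
\begin{equation}\label{DP}
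\begin{cases}
Lu=\lambda\varepsilon u&\text{in }\R^d,\text{ almost surely},\\
u-u_p^0=e^{(|z|-h_*)\mathscr B_j(\lambda)}\bigl[(u-u_p^0)|_{\Gamma_j}\bigr]
&\text{in }\Omega_j\setminus S_{h_*},\ j=1,2.
\end{cases}
\end{equation}
The second line gives the transparent boundary condition
$\partial_{|z|}(u-u_p^0)=\mathscr B_j(\lambda)(u-u_p^0)$ on $\Gamma_j$. For a
periodic medium, $D_x$ has the spectrum $\alpha+2\pi\Z^n$ and this line is the
Rayleigh expansion.

\section{The Scattering Problem}\label{SP}

We begin with the estimate which holds for all stationary media and deduce
asymptotic completeness from it. We then turn to plane waves and to the lattice
model.

\subsection{A priori estimates}

By \eqref{inv}, the solution of \eqref{wave} which is generated by the incoming
beam $f$ is $u(t)=e^{-\ii t\sqrt H}W_-f$.

\begin{theo}\label{apriori}
Assume {\rm (S)}. Let $K,R\geq1$, $f\in\DD$, and $\lambda(p)\leq K^2$ on the
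support of $\hat f$. Then
\begin{equation}\label{AP}
\E\int_{-\infty}^\infty e(u,t;S_R)\dd t\lesssim
RK^{2d+1}\sup_p\frac{|\hat f(p)|^2}{\sin\theta}.
\end{equation}
Moreover, almost surely
\begin{equation}\label{WC}
\Ran W_-=\Ran W_+ .
\end{equation}
\end{theo}

\begin{proof}
Let $F(\lambda)$ be $\lambda$ or $\sqrt\lambda$, and put
$f_{\ell,t}=\tau_\ell e^{-\ii tF(H_0)}f$. For $g\in\HH_0$,
\[
\langle f_{\ell,t},g\rangle=\int e^{\ii\ell\cdot\alpha-\ii tF(\lambda(p))}
\hat f(p)\overline{\hat g(p)}\dd p .
\]
Divide the support of $\hat f$ into $O(K^n)$ pieces on which $j$ is fixed and
$\alpha$ lies in a cube of side $2\pi$. On each piece, take $F(\lambda(p))$ as a
variable in place of $\beta$ and use Parseval's identity in $(\ell,t)$. We get
\[
\sum_{\ell}\int_\R|\langle f_{\ell,t},g\rangle|^2\dd t\lesssim K^nC_F\|g\|^2,
\qquad C_F=\sup_p\frac{|\hat f(p)|^2}{\partial_\beta F(\lambda(p))}.
\]
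If $A$ is a Hilbert--Schmidt operator on $\HH_0$, we take $g=A^*e_k$ for an
orthonormal basis $(e_k)$ and sum over $k$. This gives
\begin{equation}\label{bessel}
\sum_\ell\int_\R\|Af_{\ell,t}\|^2\dd t\lesssim K^nC_F\|A\|_\HS^2 .
\end{equation}
The translations commute with $H_0$ and $J$, so
$\tau_\ell W_-(\omega)=W_-(\tau_\ell\omega)\tau_\ell$. By (S),
\[
\E\|e^{-\ii tF(H)}W_-f\|^2_{L^2(Q_R+(\ell,0))}
=\E\|W_-f_{\ell,t}\|^2_{L^2(Q_R)} .
\]
We sum over $\ell$, and apply \eqref{bessel} and Lemma \ref{HSL} to
$A=\one_{Q_R}\one_{[0,K^2]}(H)W_-$. The result is
\begin{equation}\label{dwell}
\E\int_\R\|e^{-\ii tF(H)}W_-f\|^2_{L^2(S_R)}\dd t\lesssim RK^{2d-1}C_F .
\end{equation}

For $F=\sqrt\lambda$ we have $\partial_\beta F=c_j\sin\theta$. Caccioppoli's
inequality gives
\[
\|\nabla u\|^2_{L^2(S_R)}\lesssim K^{-2}\|Hu\|^2_{L^2(S_{R+1})}
+K^2\|u\|^2_{L^2(S_{R+1})}.
\]
Hence \eqref{AP} follows from \eqref{dwell} for $f$, $\sqrt{H_0}f$ and $H_0f$.

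For $F=\lambda$, \eqref{dwell} and Lemma \ref{WO} show that $W_-f\in\Ran W_+$
almost surely. Using a countable dense set of $f$, we obtain
$\Ran W_-\subset\Ran W_+$. Complex conjugation gives the opposite inclusion.
\end{proof}

\subsection{Asymptotic completeness}

A periodic grating satisfies \eqref{WC}, but its guided waves are orthogonal to
both ranges. Under (R) nothing is left over.

\begin{theo}\label{main}
Assume {\rm (S)}, {\rm (U)} and {\rm (R)}. Then the following statements hold
almost surely.
\begin{enumerate}
\item The wave operators $W_\pm:\HH_0\to\HH$ are unitary. In particular, the
spectrum of $H$ is purely absolutely continuous.

\item For every solution $u$ of \eqref{wave} with initial data in
$H^1(\R^d)\times L^2(\R^d)$, there are free waves $w_\pm$ such that
\[
\lim_{t\to\pm\infty}e(u-w_\pm,t;\R^d)=0,\qquad
\lim_{|t|\to\infty}e(u,t;S_R)=0\quad\text{for every }R .
\]
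\end{enumerate}
\end{theo}

\begin{proof}
We use the notation of section \ref{LD} with the ball $B$ from (R).

\emph{Step 1. There are no guided waves in the absolutely continuous spectrum.}
Let $\Pi$ be the orthogonal projection onto $\Ran W_-$. If a medium satisfies
\eqref{WC}, then $\Pi$ is real. Since $\rho(\lambda)$ is the density of the
measure $I\mapsto M\one_I(H)\Pi M^*$, it is real for almost every $\lambda$.

Fix $m$. By Theorem \ref{apriori} and Fubini's theorem, for almost all values of
the other random variables, \eqref{WC} holds for almost every value of $\xi_m$.
A subset of the line has only countably many isolated points, and the law of
$\xi_m$ has no atoms. Thus almost every medium satisfies \eqref{WC} and has the
following property: for each $m$ there are nonzero numbers $s_k\to0$ such that
the media $(\varepsilon+s_kb_m,\mu)$ satisfy \eqref{WC} as well. Fix such a
medium.

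Let $\rho_k$ correspond to $\varepsilon+s_kb_m$. For almost every $\lambda$,
Lemma \ref{LS} gives, as $k\to\infty$,
\[
\rho_k=(I-\lambda s_kGb_m)^{-1}\rho\,(I-\lambda s_kb_mG^*)^{-1}
=\rho+\lambda s_k(Gb_m\rho+\rho b_mG^*)+O(s_k^2).
\]
Since $\rho_k$ and $\rho$ are real, so is $Gb_m\rho+\rho b_mG^*$. This means
that $G_2b_m\rho=\rho b_mG_2$, or, by \eqref{split},
\begin{equation}\label{comm}
\sigma b_m\rho=\rho b_m\sigma .
\end{equation}
The left side maps into $\Ran\Theta$ and the right side into $\Ran\Psi$, so both
vanish. As $\Theta$ and $\Psi$ are injective, we get $\Theta^*b_m\Psi=0$ for all
$m$. The completeness of the $b_m$ now shows that
\[
\psi\bar v=0\quad\text{in }B\qquad\text{for all }\psi\in\Ran\Psi,\
v\in\Ran\Theta .
\]
Choose $\psi\neq0$. It is continuous, so each $v$ vanishes on an open set, and
$v=0$ by (U). Hence $\hh_{\rm g}(\lambda)=\{0\}$ for almost every $\lambda$. In
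other words, $\Ran W_-$ is the whole absolutely continuous subspace.

\emph{Step 2. A mode cannot be trapped by tuning one parameter.}
In this step and the next we condition on $(\varepsilon^\flat,\mu)$, and $G$
refers to that medium. Let $Z$ be the null set of $\lambda>0$ for which
$G(\lambda)$ does not exist or $G_2=0$. Write $\xi=(s,\xi')$ with $s=\xi_0$, and
put
\[
N(\lambda,s,\xi')=\ker\bigl(I-\lambda G(\lambda)q(s,\xi')\bigr).
\]
We claim that, for each $\lambda\notin Z$ and almost every $\xi'$,
\begin{equation}\label{nok}
N(\lambda,s,\xi')=\{0\}\quad\text{for all }s\in[-1,1].
\end{equation}

For a closed interval $I\subset[-1,1]$ with rational endpoints and an integer
$r\geq1$, let $A_{I,r}$ be the set of $\xi'$ such that
$\dim N(\lambda,s,\xi')\geq r$ for some $s\in I$. It is compact in the product
topology. As in Step 1, almost every $\xi'$ has the following property: whenever
$\xi'\in A_{I,r}$ and $m\geq1$, the point $\xi'$ is not isolated in
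$A_{I,r}\cap(\xi'+\R e_m)$, where $e_m$ is the $m$th coordinate vector. Suppose
that \eqref{nok} fails for such a $\xi'$ at some $s$. Put $q=q(s,\xi')$ and
$N=N(\lambda,s,\xi')$.

We use the bilinear pairing $(f,g)=\int_Bfg$, for which $G$ is symmetric. If
$v=\lambda Gqv$, then $\lambda\langle Gqv,qv\rangle=\int q|v|^2$ is real. Since
$G_2\geq0$, it follows that
\begin{equation}\label{nonrad}
G_2qv=0 .
\end{equation}
Thus $N$ is invariant under complex conjugation, and we fix a real
$v\in N\setminus\{0\}$. Choose $\psi_0\in\Ran G_2\setminus\{0\}$. The
annihilator of $\Ran(I-\lambda Gq)$ is $\ker(I-\lambda qG)=qN$, and it
annihilates $\psi_0$ by \eqref{nonrad}. The Fredholm alternative gives $\psi$
with
\[
(I-\lambda Gq)\psi=\psi_0 .
\]
Since $(b_0v,v)>0$, we may add a multiple of $v$ to $\psi$ so that
$(b_0v,\psi)=0$.

Fix $m\geq1$. Take $r=\dim N$ and let $I$ shrink to $s$. We obtain $s_k\to s$
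and nonzero $\eta_k\to0$ such that the kernels $N_k$ for
\[
q_k=q+(s_k-s)b_0+\eta_kb_m
\]
have dimension at least $r$. The operator $I-\lambda Gq$ is bounded below on
$N^\perp$, so the unit vectors of $N_k$ lie within $o(1)$ of $N$. For large $k$,
the orthogonal projection from $N_k$ to $N$ is therefore bijective, and there
are $v_k\in N_k$ with $v_k\to v$. For both $y=v$ and $y=\psi$ we have
\[
((q_k-q)v_k,y)=(q_kv_k,(I-\lambda Gq)y)=0,
\]
where \eqref{nonrad} for $q_k$ is used in the case $y=\psi$. That is,
\[
\frac{s_k-s}{\eta_k}\,(b_0v_k,y)+(b_mv_k,y)=0 .
\]
The choice $y=v$ shows that $(s_k-s)/\eta_k$ is bounded. The choice $y=\psi$
then gives $(b_mv,\psi)=0$. This holds for all $m\geq0$, so $v\psi=0$ in $B$.

For $g\in L^2(B)$, both $Gg$ and $G^*g$ solve
$(L-\lambda\varepsilon^\flat)y=g$ in $B$. Hence
$(L-\lambda\varepsilon^\flat)\psi_0=0$, and both $v$ and $\psi$ solve
$Ly=\lambda(\varepsilon^\flat+q)y$ in $B$. As $v\neq0$, (U) gives $\psi=0$. This
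contradicts $\psi_0\neq0$ and proves the claim.

\emph{Step 3. There is no singular spectrum.}
Condition \eqref{nok} is measurable in $(\lambda,\xi')$, since it says that the
lower bound of $I-\lambda Gq(s,\xi')$ has a positive minimum over $s$. By
Fubini's theorem, for almost every $\xi'$ there is a null set $Z'\supset Z$
outside which \eqref{nok} holds. Fix such a $\xi'$, and let $H^{(s)}$ and
$G^{(s)}$ correspond to $\varepsilon^\flat+q(s,\xi')$. For $\lambda\notin Z'$
the operator
\[
G^{(s)}(\zeta)=\bigl(I-\zeta G(\zeta)q(s,\xi')\bigr)^{-1}G(\zeta)
\]
has a limit as $\zeta\to\lambda+\ii0$. For $g\in L^2(B)$, let $\nu_s$ be the
spectral measure of $M^*b_0^{1/2}g$ for $H^{(s)}$. By de la Vall\'ee Poussin's
theorem, its singular part is carried by $Z'$, and this set does not depend on
$s$.

Put $K_s=\zeta b_0^{1/2}G^{(s)}(\zeta)b_0^{1/2}$ for ${\rm Im}\,\zeta>0$. Then
\[
K_s=(I-sK_0)^{-1}K_0,\qquad
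{\rm Im}\langle K_sg,g\rangle=\int\lambda\,{\rm Im}\frac1{\lambda-\zeta}
\dd\nu_s(\lambda)\geq0 .
\]
If ${\rm Im}\,s>0$ and $y=K_0(g+sy)$, then ${\rm Im}\,K_0\geq0$ gives
${\rm Im}\langle y,g\rangle\geq({\rm Im}\,s)\|y\|^2$. As $K_0$ is compact,
$s\mapsto\langle K_sg,g\rangle$ extends analytically to the upper half-plane.
There it has nonnegative imaginary part and is bounded by
$\|g\|^2/{\rm Im}\,s$. The Herglotz representation yields
$\int_{-1}^1{\rm Im}\langle K_sg,g\rangle\dd s\leq\pi\|g\|^2$. Integrate over
${\rm Re}\,\zeta$ in an open set $O$, let ${\rm Im}\,\zeta\to0$, and use Fatou's
lemma. We find
\[
\int_{-1}^1\int_O\lambda\dd\nu_s(\lambda)\dd s\leq|O|\,\|g\|^2 .
\]
Hence $\nu_s(Z')=0$, and $\nu_s$ is absolutely continuous, for almost every $s$.
We use a countable dense set of $g$ and recall that $b_0>0$ in $B$ and that
$\xi_0$ has a density. Almost surely, $\Ran M^*$ lies in the absolutely
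continuous subspace, so the elements of the singular subspace vanish in $B$. By
\eqref{cyc} this subspace is trivial. Together with Step 1 and \eqref{WC}, this
proves (1).

\emph{Step 4. The wave equation.}
For $f,g\in\DD$ consider
\[
u=e^{-\ii t\sqrt H}W_+f+e^{\ii t\sqrt H}W_-g,\qquad
w=e^{-\ii t\sqrt{H_0}}f+e^{\ii t\sqrt{H_0}}g .
\]
They have the same energy. By \eqref{inv}, $u-Jw$ and $\partial_t(u-Jw)$ tend to
zero in $\HH$ as $t\to\infty$. Since $H(u-Jw)$ is bounded, $\nabla(u-Jw)$ tends
to zero as well. In view of \eqref{nsp}, both limits in (2) hold for this $u$ as
$t\to\infty$, with $w_+=w$. By (1), such solutions are dense in the energy norm.
The general case follows from the conservation of energy, and the case
$t\to-\infty$ by time reversal.
\end{proof}

\subsection{Well-posedness for plane waves}

By Lemma \ref{HSL}, the operator $\one_QW_-\one_{[0,K^2]}(H_0)$ is
Hilbert--Schmidt for bounded $Q$. Hence there are functions
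$u_p\in L^2_{\rm loc}(\R^d)$, defined for almost every $p$, such that
$W_-f=\int\hat f(p)u_p\dd p$ for $f\in\DD$.

\begin{theo}\label{plane}
Assume {\rm (S)}. For almost every $p$, the problem \eqref{DP} has a unique
solution, namely $u_p$. For every bounded measurable $Q$ and every Borel set
$I\subset[0,K^2]$,
\begin{equation}\label{LDOS}
\int_{\lambda(p)\in I}\|u_p\|^2_{L^2(Q)}\dd p\leq\|\one_Q\one_I(H)\|_\HS^2
\lesssim|Q|K^d .
\end{equation}
If {\rm (U)} and {\rm (R)} hold too, the first inequality is almost surely an
equality.
\end{theo}

The equality says that the intensity produced by isotropic illumination is the
full local density of states. It is a wave version of the ergodic hypothesis
behind Yablonovitch's light trapping limit \cite{Yab}.

\begin{proof}
The left side of \eqref{LDOS} equals $\|\one_Q\one_I(H)W_-\|^2_\HS$. So
\eqref{LDOS} and the case of equality follow from Lemma \ref{HSL} and Theorem
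\ref{main}.

To prove existence, consider for $0<\eta<1$ the Abel means
\[
W_\eta=\eta\int_0^\infty e^{-\eta t}e^{-\ii tH}Je^{\ii tH_0}\dd t,
\]
which converge strongly to $W_-$ as $\eta\to0$. An integration by parts gives
$W_\eta f=\int\hat f(p)u_{p,\eta}\dd p$ for $f\in\DD$, where
\[
u_{p,\eta}=Ju_p^0-(H-\lambda(p)-\ii\eta)^{-1}Vu_p^0 .
\]
Here the resolvent acts on functions with uniformly bounded local $L^2$ norms,
since it decays exponentially off the diagonal \cite{CT}. The field $u_{p,\eta}$
is $\alpha$-stationary and solves
$(H-\lambda-\ii\eta)u_{p,\eta}=-\ii\eta Ju_p^0$. For $|z|>h_*$, the difference
$u_{p,\eta}-u_p^0$ is a bounded $Y_\alpha$-valued solution of
$y''=\mathscr B_j(\lambda+\ii\eta)^2y$. It therefore satisfies the second line
of \eqref{DP} with $\mathscr B_j(\lambda+\ii\eta)$ in place of
$\mathscr B_j(\lambda)$.

The operator $(H+1)^dJ\one_{[0,K^2]}(H_0)$ is bounded independently of the
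medium, because the coefficients are constant on the support of $\chi$. By Lemma
\ref{HSL}, $\|\one_QW_\eta\one_{[0,K^2]}(H_0)\|_\HS$ is bounded uniformly in
$\eta$ and $\omega$. With Caccioppoli's inequality we get, for every ball $Q$,
\[
\sup_\eta\ \E\int_{\lambda(p)\leq K^2}\|u_{p,\eta}\|^2_{H^1(Q)}\dd p<\infty .
\]
Thus $u_{p,\eta}\to u_p$ weakly in these spaces. Moreover,
$\|\mathscr B_j(\lambda+\ii\eta)-\mathscr B_j(\lambda)\|\lesssim\eta^{1/2}$. The
stationarity, the equation, and the radiation condition all pass to the weak
limit, so $u_p$ solves \eqref{DP} for almost every $p$.

To prove uniqueness, fix $\alpha$. On the separable Hilbert space of
$\alpha$-stationary fields in $S_{h_*}$ with $\E\|u\|^2_{H^1(Q_{h_*})}<\infty$,
define
\[
a_\lambda(u,v)=\E\int_{Q_{h_*}}\bigl(\mu^{-1}\nabla u\cdot\nabla\bar v
-\lambda\varepsilon u\bar v\bigr)-\sum_{j=1}^2\mu_j^{-1}
\langle\mathscr B_j(\lambda)u|_{\Gamma_j},v|_{\Gamma_j}\rangle_{Y_\alpha}.
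\]
The difference of two solutions lies in the null space of $a_\lambda$, as the
lateral terms in Green's formula cancel by stationarity. After removal of the
factor $e^{\ii\alpha\cdot x}$, the form is norm continuous in
$(\alpha,\lambda)$. Hence the orthogonal projection $P_\lambda$ onto its null
space is jointly measurable. It suffices to show, for each $v$, that
$v_\lambda=P_\lambda v$ vanishes for almost every $\lambda$.

Let $g_{j,\lambda}=v_\lambda|_{\Gamma_j}$. The identity
${\rm Im}\,a_\lambda(v_\lambda,v_\lambda)=0$ shows that $g_{j,\lambda}$ lies in
the spectral subspace $\{|D_x|^2\geq c_j^{-2}\lambda\}$. There
$\gamma_{j,\lambda}=-\mathscr B_j(\lambda)$ is nonnegative. Let
$\lambda'\neq\lambda$. On the intersection of the two spectral subspaces,
\[
\gamma_{j,\lambda}^2-\gamma_{j,\lambda'}^2=c_j^{-2}(\lambda'-\lambda),\qquad
\gamma_{j,\lambda}+\gamma_{j,\lambda'}\geq c_j^{-1}|\lambda-\lambda'|^{1/2}.
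\]
Dividing
$a_\lambda(v_\lambda,v_{\lambda'})
-\overline{a_{\lambda'}(v_{\lambda'},v_\lambda)}=0$ by $\lambda'-\lambda$, we
obtain
\[
\E\int_{Q_{h_*}}\varepsilon v_\lambda\bar v_{\lambda'}
+\sum_{j=1}^2\varepsilon_j\int_0^\infty
\langle e^{-y\gamma_{j,\lambda}}g_{j,\lambda},
e^{-y\gamma_{j,\lambda'}}g_{j,\lambda'}\rangle\dd y=0 .
\]
The absolute value of the last integrand has integral
$O(|\lambda-\lambda'|^{-1/2})$. We may therefore integrate over $\lambda$ and
$\lambda'$ in a bounded interval $I$ and change the order of integration. Each
term becomes a squared norm. Hence $\int_Iv_\lambda\dd\lambda=0$ for every $I$,
which completes the proof.
\end{proof}

\subsection{The lattice model}

In this subsection $H_0$ is the adjacency operator in
$\ell^2(\Z^n\times\{1,2,\dots\})$, $n\geq1$. Its spectrum is $I_0=[-2d,2d]$. The
Anderson surface model of \cite{JL1, JL2} is $H=H_0+\omega$, where $\omega$ is a
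real potential supported on the boundary $\{z=1\}$. Here one random parameter
per site is enough.

\begin{theo}\label{lattice}
Let the boundary values of $\omega$ be independent and identically distributed
with a density. Then almost surely the wave operators of the pair $(H,H_0)$
satisfy $\Ran W_\pm=\Ran\one_{I_0}(H)$.
\end{theo}

\begin{proof}
The free waves are $e^{\ii\alpha\cdot x}\sin\beta z$, with $\alpha$ in the torus,
$0<\beta<\pi$, and $\lambda=2\sum_i\cos\alpha_i+2\cos\beta$. Take
$J=\one_{\{z\geq2\}}$, which does not change the wave operators. Then
$V=[H_0,J]$ is independent of $\omega$ and is supported in $\{z\leq2\}$. Since
$\partial_\beta\lambda=-2\sin\beta\neq0$ and $\sin^2(\beta z)/\sin\beta$ is
bounded for each $z$, the proof of Lemma \ref{WO} gives the existence of $W_\pm$
and the criterion for $\Ran W_+$. Restrictions to finite sets have finite rank,
which replaces Lemma \ref{HSL}. The proofs of \eqref{WC} and of Lemmas \ref{EE}
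and \ref{LS} now apply, with $B$ a finite subset of the boundary. The identity
of Lemma \ref{LS} reads $(I+Gq)\Psi'=\Psi$.

Let $o$ be a boundary site, and let $\delta_o$ be its unit vector. We vary
$\omega(o)$ as in Step 1 above and let $B$ exhaust the boundary. Then
\eqref{comm} gives, almost surely and for almost every $\lambda$,
\[
\sigma(r,o)\rho(o,o)=\rho(r,o)\sigma(o,o)\quad\text{for all boundary sites }r .
\]
A solution of $Hu=\lambda u$ which vanishes on the boundary vanishes everywhere,
by recursion in $z$. The injectivity of $\Phi(\lambda)$ thus shows that both
sides are zero. In particular,
\begin{equation}\label{prod}
\rho(o,o)\sigma(o,o)=0 .
\end{equation}

We claim that the set $Z=\{\lambda\in I_0:\rho(o,o)=0\}$ is almost surely null.
Let $B\ni o$ be finite, and let $\omega^B$ be obtained from $\omega$ by setting
it to zero on $B$. Mark its objects by the index $B$. Then
\[
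\rho(o,o)=\|\Psi_B^*(I+qG_B^*)^{-1}\delta_o\|^2,\qquad q=\omega|_B .
\]
For fixed $\omega^B$ and $\lambda$, this is a rational function of $q$ with the
value $\rho_B(o,o)$ at $q=0$. If that value is not zero, the function is nonzero
for almost every $q$. By Fubini's theorem, almost surely $\rho_B(o,o)=0$ almost
everywhere on $Z$, for every $B$. This means that
\[
\langle W_-(\omega^B)\one_Z(H_0)f,\delta_o\rangle=0\quad\text{for all }f .
\]
As $B$ exhausts the boundary, $H_0+\omega^B\to H_0$ in the strong resolvent
sense. The limit defining $W_-f$ is uniform in the potential, because $V$ does
not depend on it. Hence $W_-(\omega^B)\to W_-(0)=I$ strongly, and
$\one_Z(H_0)\delta_o=0$. The spectral density of $\delta_o$ for $H_0$ is
positive in the interior of $I_0$, and the claim follows.

By \eqref{prod}, $\sigma(o,o)=0$ for every boundary site $o$. So
$\hh_{\rm g}(\lambda)=\{0\}$ for almost every $\lambda\in I_0$. Finally, it is
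proved in \cite{JL1} that $H$ almost surely has no singular spectrum in $I_0$
when the values of the potential are independent and have densities. Together
with \eqref{WC}, this proves the theorem.
\end{proof}

\section{Conclusion}\label{CL}

A stationary layer returns all the energy which it receives from outside, and
its diffraction problem is well posed for almost every incident plane wave. With
local randomness, the layer also radiates all the energy which starts inside it,
whatever the dimension and the strength of the disorder. The proof compares a
medium with its local modifications and uses no information about localization.

The argument gives no rate for the decay in Theorem \ref{main}. In the continuum
it requires infinitely many random parameters per cell, acting on the
coefficient of $\partial_t^2u$. We have not proved completeness when only an
interface is random, or when only the principal part is random, as for the
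transverse magnetic polarization in a nonmagnetic medium. Theorems \ref{apriori}
and \ref{plane} do apply in those cases. The full Maxwell system is a natural
next problem.

\begin{thebibliography}{99}

\bibitem{AHS} S. Agmon, I. Herbst, and E. Skibsted, Perturbation of embedded
eigenvalues in the generalized $N$-body problem, Comm. Math. Phys., 122 (1989),
411--438.

\bibitem{Al} G. Alessandrini, Strong unique continuation for general elliptic
equations in 2D, J. Math. Anal. Appl., 386 (2012), 669--676.

\bibitem{BHLW} G. Bao, B. Hu, P. Li, and J. Wang, Analysis of time-domain
Maxwell's equations in biperiodic structures, Discrete Contin. Dyn. Syst. Ser.
B, 25 (2020), 259--286.

\bibitem{BS} A.-S. Bonnet-Bendhia and F. Starling, Guided waves by
electromagnetic gratings and non-uniqueness examples for the diffraction
problem, Math. Methods Appl. Sci., 17 (1994), 305--338.

\bibitem{BK} R. M. Burton and M. Keane, Density and uniqueness in percolation,
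Comm. Math. Phys., 121 (1989), 501--505.

\bibitem{CE} S. N. Chandler-Wilde and J. Elschner, Variational approach in
weighted Sobolev spaces to scattering by unbounded rough surfaces, SIAM J. Math.
Anal., 42 (2010), 2554--2580.

\bibitem{CMT} S. N. Chandler-Wilde, P. Monk, and M. Thomas, The mathematics of
scattering by unbounded, rough, inhomogeneous layers, J. Comput. Appl. Math.,
204 (2007), 549--559.

\bibitem{CH} J.-M. Combes and P. D. Hislop, Localization for some continuous,
random Hamiltonians in $d$-dimensions, J. Funct. Anal., 124 (1994), 149--180.

\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions
for multiparticle Schr\"odinger operators, Comm. Math. Phys., 34 (1973),
251--270.

\bibitem{Da} E. B. Davies, Heat Kernels and Spectral Theory, Cambridge
University Press, Cambridge, 1989.

\bibitem{DS} E. B. Davies and B. Simon, Scattering theory for systems with
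different spatial asymptotics on the left and right, Comm. Math. Phys., 63
(1978), 277--301.

\bibitem{FK} N. Filonov and F. Klopp, Absolute continuity of the spectrum of a
Schr\"odinger operator with a potential which is periodic in some directions and
decays in others, Doc. Math., 9 (2004), 107--121.

\bibitem{FS} R. L. Frank and R. G. Shterenberg, On the scattering theory of the
Laplacian with a periodic boundary condition. II. Additional channels of
scattering, Doc. Math., 9 (2004), 57--77.

\bibitem{GL} Y. Gao and P. Li, Analysis of time-domain scattering by periodic
structures, J. Differential Equations, 261 (2016), 5094--5118.

\bibitem{GL2} Y. Gao and P. Li, Electromagnetic scattering for time-domain
Maxwell's equations in an unbounded structure, Math. Models Methods Appl. Sci.,
27 (2017), 1843--1870.

\bibitem{Go} C. Gomez, Wave propagation in shallow-water acoustic random
waveguides, arXiv:0911.5646.

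\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential
Operators III, Springer, Berlin, 1985.

\bibitem{HKZ} G. Hu, A. Kirsch, and Y. Zhong, Limiting absorption principle for
time-harmonic acoustic and electromagnetic scattering of plane waves from a
bi-periodic inhomogeneous layer, arXiv:2603.05013.

\bibitem{JL1} V. Jak\v si\'c and Y. Last, Corrugated surfaces and a.c. spectrum,
Rev. Math. Phys., 12 (2000), 1465--1503.

\bibitem{JL2} V. Jak\v si\'c and Y. Last, Surface states and spectra, Comm.
Math. Phys., 218 (2001), 459--477.

\bibitem{Ma} D. Marcuse, Mode conversion caused by surface imperfections of a
dielectric slab waveguide, Bell Syst. Tech. J., 48 (1969), 3187--3215.

\bibitem{NOM} J. Nakayama, H. Ogura, and B. Matsumoto, A probabilistic theory of
scattering from a random rough surface, Radio Sci., 15 (1980), 1049--1057.

\bibitem{Ro} M. Rosenblum, Perturbation of the continuous spectrum and unitary
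equivalence, Pacific J. Math., 7 (1957), 997--1010.

\bibitem{Wi} C. H. Wilcox, Scattering Theory for Diffraction Gratings, Springer,
New York, 1984.

\bibitem{Yab} E. Yablonovitch, Statistical ray optics, J. Opt. Soc. Amer., 72
(1982), 899--907.

\bibitem{Ya} D. R. Yafaev, Mathematical Scattering Theory: General Theory,
American Mathematical Society, Providence, RI, 1992.

\end{thebibliography}

\end{document}
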